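\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Opt}{\mathcal{OPT}}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\CS}{\mbox{\normalfont\textsc{Contract-Subtrees}}}
\newcommand{\Exchange}{\mbox{\normalfont\textsc{Exchange}}}

\title{Approximating the Maximum-Leaf Spanning Tree\\
within $3/2+\varepsilon$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the MLST (maximum-leaf spanning tree) problem, the input is a connected
undirected graph and the goal is a spanning tree with as many leaves as
possible. The problem is MAX SNP-hard, and the best performance guarantee for
general graphs has been $2$ since 1998. This paper gives a deterministic
polynomial-time algorithm with performance guarantee $3/2+\varepsilon$, for
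every fixed $\varepsilon>0$.

The algorithm repeatedly contracts a small subtree of the graph and breaks the
cycles that this creates in the current spanning tree. Its analysis rests on a
bound that holds in every contraction of the graph. The same analysis shows
that the performance guarantee of $k$-\Exchange, the plain local-improvement
algorithm, is at most $2+O(1/k)$.
\end{abstract}

\section{Introduction}
When a message is broadcast along a spanning tree of a network, only the
internal vertices of the tree have to relay it. This leads to one of the
classical problems of network design: given a connected undirected graph, find
a {\em maximum-leaf spanning tree (MLST)}. Equivalently, find a connected
dominating set that omits as many vertices as possible.

The problem is NP-hard \cite[problem ND2]{GJ}. Galbiati, Maffioli and
Morzenti~\cite{GMM} show that it is MAX SNP-hard, so it has no polynomial-time
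approximation scheme unless P$=$NP. We say that an algorithm has {\em
performance guarantee} $c$ if its tree always has at least $1/c$ times the
maximum number of leaves.

Lu and Ravi~\cite{LR92} give the first constant guarantees. They show that
local improvement achieves $5$ when one edge is exchanged at a time, and $3$
when two are. They later achieve $3$ in nearly linear time~\cite{LR98}. In
1998, Solis-Oba~\cite{SO} obtained a guarantee of $2$ with a greedy algorithm;
see also Solis-Oba, Bonsma and Lowski~\cite{SBL}. Liao and Lu~\cite{LL} give a
simpler algorithm with the same guarantee.

To our knowledge, it has remained open whether any guarantee below $2$ is
possible in general graphs. Smaller constants are known for special classes.
For cubic graphs, Lory\'s and Zwo\'zniak~\cite{LZ} achieve $7/4$; Correa,
Fernandes, Matamala and Wakabayashi~\cite{CFMW} achieve $5/3$; and Bonsma and
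Zickfeld~\cite{BZ} achieve $3/2$.

\subsection{Our Results}
For every fixed $\varepsilon>0$, we give a deterministic algorithm for the MLST
problem with performance guarantee $3/2+\varepsilon$. It runs in
$n^{O(1/\varepsilon)}$ time on an $n$-vertex graph. Thus the guarantee known
for cubic graphs holds, up to $\varepsilon$, for all graphs.

Our analysis has a parallel in the work of Khuller, Raghavachari and Young~\cite{KRY} on
the minimum equivalent digraph. They observe that an optimal solution can be
consumed by contracting cycles one at a time, and that this reduces {\em every}
contraction of the graph to a single vertex. Counting the vertices lost gives
one bound on the optimum for each contraction. They add up these bounds over a
nested sequence of contractions, and they use the result to analyze both a
greedy algorithm and a local-improvement algorithm.

We use similar bounds, with small subtrees in the place of cycles. The bounds for
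all contractions together form a linear program. Our algorithm keeps a spanning
tree, and a step contracts one subtree and breaks the resulting cycles. Adding
up the bounds over nested contractions of the current tree shows that, on
average, a step can remove edges that we want to be rid of.

The main new ingredient is the measure of progress. A step that lowers the
degree of a vertex from three to two gains no leaf, but it prepares for one.
The credit given for such a step differs from vertex to vertex, and depends on
how close the vertex is to being a leaf in the solution of the linear program.
The analysis then reduces to one inequality about a single vertex.

If progress is measured simply by the number of leaves, then the linear program
need not be solved. We show in this way that $k$-\Exchange, which exchanges up
to $k$ edges whenever that gains a leaf, has performance guarantee at most
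$2+O(1/k)$. The algorithms analyzed in \cite{LR92} are the cases $k=1$ and
$k=2$.

\subsection{Other Related Work}
Several of our tools come from work on Steiner trees. The constraints of our
linear program are those of Warme's relaxation for spanning trees of
hypergraphs~\cite{Warme}, in the partition form studied by Chakrabarty,
K\"onemann and Pritchard~\cite{CKP}. Lemma~\ref{bridge} is a form of the Bridge
Lemma of Byrka, Grandoni, Rothvo\ss\ and Sanit\`a~\cite{BGRS}; we include its
short proof. Local search that is guided by a function other than the objective
is called {\em non-oblivious}, after Khanna, Motwani, Sudan and
Vazirani~\cite{KMSV}. Traub and Zenklusen~\cite{TZ} apply it to Steiner trees
and to tree augmentation.

Kleitman and West~\cite{KW} study how many leaves are forced by the minimum
degree. Guha and Khuller~\cite{GK} give logarithmic guarantees for the
complementary problem of minimizing the size of a connected dominating set.

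For the {\em directed} MLST problem, Daligault and Thomass\'e~\cite{DT} achieve
a guarantee of $92$, and Neuwohner~\cite{Neu} achieves $4/3$ in acyclic
digraphs. The latter result relies on the fact that every choice of parents
gives a tree, which fails in undirected graphs.

\section{Preliminaries}
Let $G=(V,E)$ be a connected simple graph with $n\ge 3$ vertices and $m$ edges.
Let $\Opt(G)$ be the largest number of leaves in a spanning tree of $G$.

For a subtree $X$ of $G$ with at least one edge, $L(X)$ is its number of leaves
and $d_X(v)$ is the degree of $v$ in $X$ (zero if $v$ is not in $X$). The {\em
excess} of $X$ is
\begin{equation}\label{excess}
\ex(X)=\sum_{v}\max\{d_X(v)-2,\,0\}=L(X)-2 .
\end{equation}
The two expressions agree because the degrees of $X$ sum to $2|V(X)|-2$.

Throughout, $k\ge 10$ is a fixed even integer. A {\em piece} is a subtree of
$G$ with at least one and at most $k$ edges.

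{\em Contracting} a set of vertices merges them into one vertex. All edges are
kept, including loops and parallel edges. Contracting a piece means contracting
its vertex set. For a partition $\cP$ of $V$, the graph $G/\cP$ results from
contracting each part. Let $r_\cP(X)$ be one less than the number of parts that
meet the piece $X$. This is the number of vertices lost when $X$ is contracted
in $G/\cP$.

\section{Upper Bounds on $\Opt(G)$}
We first show that a spanning tree can be cut into pieces with little loss of
excess.

\begin{lemma}[Subtree Lemma]\label{subtree}
The edges of any spanning tree $T$ can be partitioned into pieces whose total
excess is at least $(1-8/k)\ex(T)$.
\end{lemma}

\begin{proof}
To {\em split} a tree at a vertex $w$ is to partition its edges into two
subtrees that share only $w$. By (\ref{excess}), a split lowers the total
excess by at most two, and not at all if $w$ has degree two.

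First split $T$ at every vertex of degree two. Let $Y$ be one of the resulting
trees. It has $\ex(Y)+2$ leaves and at most $\ex(Y)$ other vertices, so it has
at most $2\ex(Y)+1$ edges.

Let $q=k/2$, and root $Y$ anywhere. While the tree has more than $k$ edges, do
the following. Take a deepest vertex $w$ with at least $q$ edges below it. A
{\em branch} at $w$ consists of an edge from $w$ to a child and all the edges
below that child; it has at most $q$ edges. Collect branches at $w$ until they
have at least $q$ edges in all. They then have fewer than $2q=k$ edges. Split
them off as a piece. What remains at the end of this process is also a piece.

Each split takes at least $q$ edges, and at least one edge remains at the end.
Hence $Y$ is split at most $2\ex(Y)/q$ times, and the excess lost is at most
$4\ex(Y)/q=8\ex(Y)/k$. Summing over $Y$ proves the lemma.
\end{proof}

The next lemma resembles the counting argument of \cite{KRY}.

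\begin{lemma}[Contraction Lemma]\label{contraction}
If the pieces $X_1,\dots,X_t$ partition the edges of a spanning tree, then for
every partition $\cP$ of $V$,
\[ \sum_{i=1}^t r_\cP(X_i)\ge|\cP|-1 . \]
\end{lemma}

\begin{proof}
In $G/\cP$, contract $X_1,\dots,X_t$ in turn. The $i$th contraction loses at
most $r_\cP(X_i)$ vertices. The union of the pieces is connected and spanning,
so only one of the $|\cP|$ vertices is left.
\end{proof}

Consider the following linear program, with a variable $x_X\ge0$ for each
piece $X$.
\begin{align}
\text{maximize}\quad & 2+\sum_X x_X\ex(X) \notag\\
\text{subject to}\quad & \sum_X x_X\,|E(X)| = n-1, \label{size}\\
& \sum_X x_X\,r_\cP(X)\ge|\cP|-1
  \quad\text{for every partition $\cP$ of $V$.} \label{partition}
\end{align}
Apply Lemma~\ref{subtree} to an optimal tree, and give each of the resulting
pieces weight one. By Lemma~\ref{contraction}, this is a feasible solution.
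Hence the optimal value $\lambda$ of the program satisfies
\begin{equation}\label{relax}
\lambda\ \ge\ 2+(1-8/k)(\Opt(G)-2)\ \ge\ (1-8/k)\,\Opt(G).
\end{equation}

Fix an optimal solution $x$. For each vertex $v$ and integer $j\ge1$, define
\[
z_v(j)=\sum_{X:\ d_X(v)\ge j}x_X
\qquad\text{and}\qquad
\ell_v=2-z_v(1)-z_v(2).
\]
The number $\ell_v$, which may be negative, measures the extent to which $v$ is
a leaf in $x$.

\begin{lemma}[Leaf Lemma]\label{leaf}
(i) $\sum_v\ell_v=\lambda$.
(ii) For every $v$ and every $j\ge2$, we have $z_v(j)\le1-\ell_v$. In
particular, $\ell_v\le1$.
\end{lemma}

\begin{proof}
The coefficient of $x_X$ in $\sum_v\bigl(z_v(1)+z_v(2)\bigr)$ is
$2|V(X)|-L(X)=2|E(X)|-\ex(X)$. By (\ref{size}),
\[ \sum_v\ell_v=2n-2(n-1)+\sum_X x_X\ex(X)=\lambda . \]
For (ii), let $\cP$ have the two parts $\{v\}$ and $V-\{v\}$. Then $r_\cP(X)$
is one if $X$ contains $v$, and zero otherwise. So (\ref{partition}) gives
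$z_v(1)\ge1$, and therefore
$z_v(j)\le z_v(2)=2-z_v(1)-\ell_v\le1-\ell_v$.
\end{proof}

\section{Subtree-Contraction Algorithm}\label{sec-alg}
A system of {\em prices} assigns to each vertex $v$ a sequence
$p_v(1)\ge p_v(2)\ge\cdots\ge0$ with finitely many nonzero terms. The {\em
potential} of a spanning tree $T$ is
\[ \Phi(T)=\sum_v\ \sum_{j>d_T(v)}p_v(j). \]
Thus lowering the degree of $v$ from $j$ to $j-1$ earns $p_v(j)$. The {\em
cost} of an edge $uv$ of $T$ is
\[ c(uv)=p_u(d_T(u))+p_v(d_T(v)), \]
and the cost of a set of edges is the sum of their costs.

For a spanning tree $T$ and a piece $X$, define a new tree $T_X$ as follows.
List the edges of $T$ as $e_1,\dots,e_{n-1}$ in order of non-decreasing cost,
using the same order for all pieces. Contract $X$, and let $R_X$ be the set of
edges $e_i$ that close a cycle (possibly a loop) with $e_1,\dots,e_{i-1}$ in the
contracted graph. As in Kruskal's algorithm, $T-R_X$ is a spanning tree of the
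contracted graph. It therefore shares no edge with $X$, and
\[ T_X=(T-R_X)\cup X \]
is a spanning tree of $G$.

The algorithm uses the prices in Table~\ref{t-prices}. Since $\ell_v\le1$, each
row of the table is nonnegative and non-increasing.

\begin{table}[h]
\centering
\begin{tabular}{|c|c|c|c|c|c|}\hline
 & $p_v(1)$ & $p_v(2)$ & $p_v(3)$ & $p_v(4)$ & $p_v(j)$, $j\ge5$\\ \hline
$\ell_v\le0$ & $0$ & $0$ & $0$ & $0$ & $0$\\
$0<\ell_v\le2/3$ & $7$ & $7$ & $\ell_v/(1-\ell_v)$ & $0$ & $0$\\
$2/3<\ell_v\le1$ & $7$ & $7$ & $2$ & $3\ell_v-2$ & $0$\\ \hline
\end{tabular}
\caption{The prices at vertex $v$}
\label{t-prices}
\end{table}

\begin{tabbing}
999\=999\=\kill
$\CS_k(G)$\\
1\> Solve the linear program, and set the prices from Table~\ref{t-prices}.\\
2\> $T\leftarrow$ any spanning tree of $G$\\
3\> {\bf while} some piece $X$ has $\Phi(T_X)>\Phi(T)+1/n$\\
4\> \> $T\leftarrow T_X$\\
5\> {\bf return} $T$
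\end{tabbing}

The running time is discussed in Section~\ref{sec-imp}. The rest of this
section proves the performance guarantee.

\begin{theorem}\label{mainthm}
$\CS_k(G)$ returns a spanning tree with at least $2\lambda/3$ leaves. Its
performance guarantee is at most
\[ c_k=\frac32\cdot\frac{k}{k-8}=\frac32+\frac{12}{k-8}. \]
\end{theorem}

\subsection{The Average Effect of a Contraction}
The two lemmas of this subsection hold for any system of prices and any
spanning tree $T$. The first says that the removed edges, weighted by $x$, cost
at least as much as all of $T$.

\begin{lemma}[Bridge Lemma]\label{bridge}
$\sum_X x_X\,c(R_X)\ge c(T)$.
\end{lemma}

\begin{proof}
For $0\le i\le n-1$, let $\cP_i$ be the partition of $V$ into the components
formed by $e_1,\dots,e_i$. It has $n-i$ parts. The edge $e_i$ joins two
different parts of $\cP_{i-1}$, and it lies in $R_X$ exactly when both of these
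parts meet $X$. In that case $r_{\cP_i}(X)=r_{\cP_{i-1}}(X)-1$, and otherwise
$r_{\cP_i}(X)=r_{\cP_{i-1}}(X)$. Since $r_{\cP_{n-1}}(X)=0$, exactly
$r_{\cP_i}(X)$ of the edges $e_{i+1},\dots,e_{n-1}$ lie in $R_X$.

Let $\delta_0=c(e_1)$, and let $\delta_i=c(e_{i+1})-c(e_i)$ for $1\le i\le n-2$.
These numbers are nonnegative. Summing by parts and applying (\ref{partition})
to each $\cP_i$ gives
\[
\sum_X x_X\,c(R_X)
=\sum_{i=0}^{n-2}\delta_i\sum_X x_X\,r_{\cP_i}(X)
\ge\sum_{i=0}^{n-2}\delta_i\,(n-1-i)
=c(T). \qedhere
\]
\end{proof}

We next account for the added edges. For a vertex $v$ and an integer $d\ge1$,
define the {\em drift}
\begin{equation}\label{drift}
D_v(d)=p_v(d)\sum_{j=1}^{d}\bigl(1-z_v(j)\bigr)\ -\ \sum_{j>d}p_v(j)\,z_v(j).
\end{equation}

\begin{lemma}[Drift Lemma]\label{driftlemma}
\[ \sum_X x_X\bigl(\Phi(T_X)-\Phi(T)\bigr)\ \ge\ \sum_v D_v(d_T(v)). \]
\end{lemma}

\begin{proof}
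Fix a piece $X$ and a vertex $v$, which need not be in $X$. Let $d=d_T(v)$ and
$b=d_X(v)$, and let $s$ be the number of edges of $R_X$ at $v$. The degree of
$v$ in $T_X$ is $d'=d-s+b$. Since $s\le d$, we have $d'\ge b$. Let $\Delta$ be
the change in the term of $\Phi$ that belongs to $v$. We claim that
\begin{equation}\label{onevertex}
\Delta\ \ge\ p_v(d)\,s\ -\ p_v(d)\min\{b,d\}\ -\sum_{d<j\le b}p_v(j).
\end{equation}

Suppose that $d'\le d$. Then $b\le d$, so the right side of (\ref{onevertex})
is $(s-b)\,p_v(d)$. Because the prices are non-increasing,
\[ \Delta=\sum_{d'<j\le d}p_v(j)\ \ge\ (d-d')\,p_v(d)=(s-b)\,p_v(d). \]
Suppose instead that $d'>d$, and let $h=\max\{b,d\}\le d'$. Then
\[
\Delta=-\sum_{d<j\le h}p_v(j)-\sum_{h<j\le d'}p_v(j)
\ \ge\ -\sum_{d<j\le b}p_v(j)-(d'-h)\,p_v(d),
\]
and $d'-h=\min\{b,d\}-s$. This proves the claim.

Multiply (\ref{onevertex}) by $x_X$, and sum over all $X$ and $v$. For a fixed
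$X$, the first terms $p_v(d)\,s$ add up to $c(R_X)$. By Lemma~\ref{bridge},
their total contribution is at least
\[ c(T)=\sum_v d_T(v)\,p_v(d_T(v)). \]
For a fixed $v$, with $d=d_T(v)$, the definition of $z_v$ gives
\[
\sum_X x_X\min\{d_X(v),d\}=\sum_{j=1}^d z_v(j)
\quad\text{and}\quad
\sum_X x_X\sum_{d<j\le d_X(v)}p_v(j)=\sum_{j>d}p_v(j)\,z_v(j).
\]
The three contributions for $v$ therefore add up to $D_v(d)$.
\end{proof}

\subsection{The Drift at a Single Vertex}
The prices are chosen to make the following lemma true.

\begin{lemma}[Price Lemma]\label{price}
With the prices of Table~\ref{t-prices}, every vertex $v$ satisfies
\[
D_v(1)\ge6\ell_v-7
\qquad\text{and}\qquad
D_v(d)\ge6\ell_v-2(d-2)\quad\text{for all } d\ge2 .
\]
\end{lemma}

\begin{proof}
We omit the subscript $v$. If $\ell\le0$, then every drift is zero and every
right side is at most zero. So assume that $0<\ell\le1$.

By Lemma~\ref{leaf}, $z(j)\le1-\ell$ for all $j\ge2$. Hence
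\begin{equation}\label{tail}
\sum_{j\ge3}p(j)z(j)\ \le\ (1-\ell)\bigl(p(3)+p(4)\bigr)\ \le\ \ell .
\end{equation}
Indeed, the middle expression is $\ell$ when $\ell\le2/3$, and it is
$3\ell(1-\ell)<\ell$ when $\ell>2/3$. Also, $(1-z(1))+(1-z(2))=\ell$ by
definition, so for $d\ge2$,
\begin{equation}\label{head}
\sum_{j=1}^d\bigl(1-z(j)\bigr)\ \ge\ (d-1)\,\ell .
\end{equation}
We now substitute into (\ref{drift}).

\medskip\noindent{\it When $d=1$:}
By (\ref{tail}),
\[ D(1)\ \ge\ 7\bigl(1-z(1)\bigr)-7z(2)-\ell\ =\ 7(\ell-1)-\ell\ =\ 6\ell-7. \]

\noindent{\it When $d=2$:}
By (\ref{tail}) and (\ref{head}), $D(2)\ge7\ell-\ell=6\ell$.

\medskip\noindent{\it When $d=3$:}
By (\ref{head}), $D(3)\ge2\ell\,p(3)-(1-\ell)\,p(4)$. If $\ell\le2/3$, this
bound equals
\[
\frac{2\ell^2}{1-\ell}\ =\ 6\ell-2+\frac{2(2\ell-1)^2}{1-\ell}\ \ge\ 6\ell-2 .
\]
If $\ell>2/3$, then $p(4)\le p(3)=2$, so the bound is at least
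$4\ell-2(1-\ell)=6\ell-2$.

\medskip\noindent{\it When $d=4$:}
If $\ell\le2/3$, then $D(4)=0\ge6\ell-4$. If $\ell>2/3$, then (\ref{head})
gives $D(4)\ge3\ell(3\ell-2)\ge2(3\ell-2)=6\ell-4$.

\medskip\noindent{\it When $d\ge5$:}
Here $D(d)=0\ge6\ell-6\ge6\ell-2(d-2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
The potential increases at each step, so the algorithm terminates. Let $T$ be
the tree returned. Every piece $X$ has $\Phi(T_X)-\Phi(T)\le1/n$, and
$\sum_X x_X\le n-1$ by (\ref{size}). By Lemma~\ref{driftlemma},
\[ \sum_v D_v(d_T(v))\ <\ 1 . \]
On the other hand, Lemma~\ref{price}, Lemma~\ref{leaf} and (\ref{excess}) give
\[
\sum_v D_v(d_T(v))\ \ge\ 6\sum_v\ell_v-7L(T)-2\ex(T)\ =\ 6\lambda-9L(T)+4 .
\]
Thus $L(T)>2\lambda/3$. By (\ref{relax}), $L(T)\ge\frac23(1-8/k)\,\Opt(G)$.
\end{proof}

For example, $c_{56}=1.75$ and $c_{128}=1.6$. The theorem also shows that
$\lambda\le\frac32\Opt(G)$ for every graph.

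\section{$k$-Exchange Algorithm}
The Drift Lemma also applies to the following algorithm, which uses neither
prices nor a linear program.

\begin{tabbing}
999\=999\=\kill
$k$-\Exchange$(G)$\\
1\> $T\leftarrow$ any spanning tree of $G$\\
2\> {\bf while} some spanning tree $T'$ with at most $k$ edges outside $T$
    has $L(T')>L(T)$\\
3\> \> $T\leftarrow T'$\\
4\> {\bf return} $T$
\end{tabbing}

There are fewer than $n$ steps, and each takes $n^{O(k)}$ time.

\begin{theorem}
The performance guarantee of $k$-\Exchange\ is at most $2k/(k-8)$.
\end{theorem}

\begin{proof}
For the analysis, give every vertex the prices $1,1,0,0,\dots$. Then $\Phi$
counts leaves. Let $T$ be the tree returned. Each $T_X$ has at most $k$ edges
outside $T$, so $\Phi(T_X)\le\Phi(T)$. By Lemma~\ref{driftlemma},
$\sum_v D_v(d_T(v))\le0$.

With these prices, $D_v(1)=\ell_v-1$ and $D_v(2)=\ell_v$, while
$D_v(d)=0\ge\ell_v-1$ for $d\ge3$. Hence $\lambda=\sum_v\ell_v$ is at most the
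number of vertices whose degree in $T$ is not two. That number is at most
$L(T)+\ex(T)<2L(T)$. The theorem follows from (\ref{relax}).
\end{proof}

\section{Implementation}\label{sec-imp}
There are at most $(m+1)^k$ pieces, and they can be listed by exhaustive
search. The linear program thus has $n^{O(k)}$ variables, but it has
exponentially many constraints. We use two results of Gr\"otschel, Lov\'asz and
Schrijver~\cite{GLS}. First, an optimal vertex of a rational polytope can be
found in polynomial time, given a polynomial-time algorithm that finds a
violated constraint whenever there is one. Second, a rational submodular
function, given by an evaluation oracle, can be minimized in polynomial time.

Let $x$ be a vector to be tested. Nonnegativity and (\ref{size}) can be checked
directly, so suppose that they hold. For $S\subseteq V$, define
\[ f(S)=|S|-1-\sum_X x_X\max\{|V(X)\cap S|-1,\,0\}. \]
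For every partition $\cP$ and piece $X$,
\[ r_\cP(X)=|E(X)|-\sum_{S\in\cP}\max\{|V(X)\cap S|-1,\,0\}. \]
Together with (\ref{size}), this gives
\[ \sum_X x_X\,r_\cP(X)-(|\cP|-1)=\sum_{S\in\cP}f(S). \]
If $f$ is nonnegative on all nonempty sets, then all the constraints
(\ref{partition}) hold. If $f(S)<0$ for a nonempty set $S$, then the partition
into $S$ and singletons gives a violated constraint, because $f$ is zero on
singletons. A convex function of $|V(X)\cap S|$ is supermodular in $S$, so $f$
is submodular. It therefore suffices to minimize $f$ over the sets that contain
$v$, for each vertex $v$ in turn. Hence line~1 of $\CS_k$ takes $n^{O(k)}$
time, and the prices are rational numbers with $n^{O(k)}$ bits.

Each vertex contributes between $0$ and $7+2+1=10$ to the potential. Each step
raises the potential by more than $1/n$, so there are at most $10n^2$ steps. A
step requires at most one run of Kruskal's algorithm for each piece. Taking $k$
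to be the least even integer with $k\ge8+12/\varepsilon$ in
Theorem~\ref{mainthm} gives our main result.

\begin{theorem}
For every fixed $\varepsilon$ with $0<\varepsilon\le1$, the MLST problem has a
deterministic $n^{O(1/\varepsilon)}$-time algorithm with performance guarantee
$3/2+\varepsilon$.
\end{theorem}

\section{Potential Improvement of $\CS_k$}
One might hope to lower the guarantee by tuning the prices. Suppose that, for
some prices, Lemma~\ref{price} held with constants $\alpha>0$, $\beta$ and
$\gamma$ in place of $6$, $7$ and $2$. The limiting guarantee would then be
$(\beta+\gamma)/\alpha$.

Consider a vertex that has degree one in pieces of total weight $1/2$, has
degree three in pieces of total weight $1/2$, and is in no other piece of
positive weight. Its values $z(j)$ are $1,\frac12,\frac12,0,\dots$, and
$\ell=\frac12$. For any prices,
\[
D(1)=-\frac{p(2)+p(3)}{2},\qquad
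D(2)=\frac{p(2)-p(3)}{2},\qquad
D(3)=p(3).
\]
These three drifts sum to zero, which forces
$\frac32\alpha-\beta-\gamma\le0$. So no lemma of this form gives less than
$3/2$. This is a limit of the vertex-by-vertex analysis; we do not claim a
matching lower bound for the algorithm.

\section{Open Problems}
The main question is whether a performance guarantee below $3/2$ is possible.
The example above suggests starting with cubic graphs, where the problem is
still APX-hard~\cite{Bon}. We also do not know whether $\lambda/\Opt(G)$ can
approach $3/2$, or whether the guarantee of $k$-\Exchange\ falls below $2$ for
some fixed $k$.

Our running time is a polynomial of high degree. It would be useful to have a
practical algorithm with a guarantee below $2$.

Finally, the Bridge Lemma depends on the freedom to break a cycle at any of its
edges, which is not available for branchings. A substitute for it might improve
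the guarantee for directed graphs.

\end{document}
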